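\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\bR{\mathbb R}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\fd{\mathfrak d}
\def\ff{\mathfrak f}

\begin{document}

\title{Vanishing viscosity limit for isentropic gas\\ with an inflow boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isentropic Navier--Stokes equations on the half-line, with any adiabatic exponent $\gamma>1$.
Gas is injected at the origin with time-dependent density and velocity, and the injection may be subsonic, sonic or supersonic.
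For bounded initial data of arbitrary size, we prove that a subsequence of solutions converges to an entropy solution of the Euler equations as the viscosity vanishes, and we determine its boundary condition.
For a limit with a trace, this condition says exactly that the trace lies in the closure of the set of end states of stationary boundary layers.
The proof grades the layer with exponentially decaying weights in the mass coordinate.
\end{abstract}

\section{Introduction}

When a viscous conservation law is posed with Dirichlet data and the viscosity tends to zero, part of the data is lost in a boundary layer, and one has to find out what remains.
For scalar equations the answer was given by Bardos, le Roux and N\'ed\'elec \cite{BLN}, and by Otto \cite{Otto} in a form that needs no traces.
Xu \cite{Xu} derived the same condition from an asymmetric exclusion process with strong reservoirs.
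That proof bounds the boundary currents by conservation and obtains strong convergence by compensated compactness.
It then tests the entropy balance against an exponentially graded weight, whose rate is tuned so that the divergent contributions of the layer cancel.
A weight of this kind appears earlier in Otto's treatment of the viscous equation, see \cite[Chapter 2]{MNRR}.

Much less is known for systems.
Dubois and LeFloch \cite{DL} introduced a boundary entropy inequality as a necessary condition on the limit.
Gisclon and Serre \cite{GS} proposed a finer condition, which depends on the viscosity: the trace should be the end state of a stationary layer that starts at the boundary datum.
This condition has been justified for smooth solutions with weak or spectrally stable layers \cite{GS,GG,GMWZ}.
For weak solutions, Joseph and LeFloch \cite{JL} prove entropy inequalities assuming a uniform bound, while their derivation of the layer condition rests on an asymptotic expansion.
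For small data, solutions that satisfy the layer condition are constructed in \cite{AMS,BS}.

For isentropic gas dynamics, compensated compactness gives solutions with large data \cite{DiP,LPS,LPT}.
Boundary value problems were treated in this way with artificial viscosity \cite{CF} and kinetic relaxation \cite{BB}.
Chen and Perepelitsa \cite{CP} proved the convergence of the Navier--Stokes solutions on the whole line.
The Navier--Stokes problems with gas entering or leaving a half-line were classified in \cite{Mat,MN}.
Recently Kang, Meng, Oh and Vasseur \cite{KMOV} studied weak--BV stability for the corresponding Euler problems, and Meng and Vasseur \cite{MV} the inviscid limit with outflow.
That approach compares a solution with one of small total variation.
To our knowledge, for the inflow problem with large data neither the existence of an inviscid limit nor its boundary condition was known.

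In this article we settle both questions.
Theorem \ref{thm:main} gives convergence along subsequences, for every $\gamma>1$ and on any time interval.
Vacuum is allowed, shocks of any strength may reach the boundary, and the boundary may become characteristic.
The boundary condition consists of one identity and two inequalities for the boundary fluxes.
It is equivalent to the closure of the Gisclon--Serre condition whenever the solution has a trace, and it is strictly stronger than the Dubois--LeFloch inequality for the energy.

The proof follows the plan of \cite{Xu}, with two changes.
First, there are no Kruzhkov entropies.
We grade the weight in the mass coordinate and apply it to the logarithm of the specific volume.
The momentum flux of a stationary flow is convex in this variable, and the resulting cancellation shows that a shock cannot stay attached to the boundary when it should move away.
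A second weight, given by a stationary layer, prevents the gas from accelerating past the sonic speed inside the layer.
Second, the estimate on $\partial_x\rho$ used in \cite{CP} is not available, because $\partial_x\rho$ flows in through the boundary at a rate that the energy does not control.
We replace it by an estimate on the effective pressure $p-\ve\partial_xu$, whose parabolic equation is known from \cite{CDNP,Hoff}.
In that estimate the boundary term has the good sign.

We do not prove that the limit has a trace, or that it is unique outside the situation of Corollary \ref{cor:strong}.
The outflow problem is not treated: there the mass flux is unknown, and the first cancellation is lost.

\bigskip
\noindent\textbf{Keywords.}
Compressible Navier--Stokes equations, Inflow problem, Vanishing viscosity, Boundary layer, Compensated compactness.

\section{One-dimensional viscous gas with an inflow boundary}

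Fix $T>0$ and $\gamma>1$.
For $\ve\in(0,1]$ consider, on $(0,T)\times(0,\infty)$,
\begin{equation}\label{eq:ns}
  \partial_t\rho+\partial_x(\rho u)=0,\qquad
  \partial_t(\rho u)+\partial_x(\rho u^2+p)=\ve\partial_x^2u,
\end{equation}
with pressure $p=\kappa\rho^\gamma$ and boundary condition
\begin{equation}\label{eq:bc}
  (\rho,u)(t,0)=(\rho_b,u_b)(t).
\end{equation}
By a choice of units we take $\kappa=\theta^2/\gamma$, where $\theta:=(\gamma-1)/2$.
The energy and its flux are
\[
  \eta:=\frac12\rho u^2+\frac p{\gamma-1},\qquad q:=u(\eta+p).
\]

\subsection{Data}\label{subsec:data}

The functions $\rho_b$ and $u_b$ are Lipschitz and strictly positive on $[0,T]$.
Fix a far field state $\rho_\infty>0$, $u_\infty\in\bR$ and initial data with $\rho_0\ge0$ and $(\rho_0-\rho_\infty,u_0-u_\infty)\in L^2\cap L^\infty$.
The viscous problem starts from data such that $Z^\ve:=(\rho_0^\ve-\rho_\infty,u_0^\ve-u_\infty)\in H^1$, $\inf\rho_0^\ve>0$ and $(\rho_0^\ve,u_0^\ve)(0)=(\rho_b,u_b)(0)$.
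We assume that
\begin{equation}\label{eq:data}
  \begin{gathered}
  \sup_\ve\Big\{\|Z^\ve\|_{L^2\cap L^\infty}+\ve\|\partial_xu_0^\ve\|_{L^2}\Big\}<\infty,\\
  \lim_{\ve\to0}\big\|(\rho_0^\ve-\rho_0,\,u_0^\ve-u_0)\big\|_{L^2}=0.
  \end{gathered}
\end{equation}
Such data always exist: mollify at scale $\ve$, raise the density to at least $\ve\rho_\infty$, and interpolate linearly on $[0,\ve]$.

A \emph{strong solution} is a solution with $\inf\rho>0$ and
\[
  \rho-\rho_\infty\in C([0,T];H^1),\qquad
  u-u_\infty\in C([0,T];H^1)\cap L^2(0,T;H^2).
\]
Its existence for fixed $\ve$ follows by classical methods, see Section \ref{subsec:exist}.

\subsection{Vanishing viscosity limit}

Let $j(t):=\rho_b(t)u_b(t)$ be the injected mass flux and let $P(v):=\kappa v^{-\gamma}$.
The state with mass flux $j$ and velocity $w>0$ has momentum flux and energy flux
\[
  g(w):=jw+P(w/j),\qquad G(w):=\frac12jw^2+\frac\gamma{\gamma-1}wP(w/j).
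\]
We omit their dependence on $t$.
Note that $G'(w)=wg'(w)$.
The function $g$ is strictly convex, with minimum at the sonic velocity $u_*:=(\theta^2j^{\gamma-1})^{1/(\gamma+1)}$.
Define
\[
  \hat u:=\max\{u_b,u_*\},\qquad
  \cA(t):=\big\{w\in(0,\hat u]:\ g(w)\ge g(\hat u)\big\}.
\]
If $u_b\le u_*$, then $\cA=(0,u_*]$.
If $u_b>u_*$, then $\cA=(0,u^\flat]\cup\{u_b\}$, where $u^\flat<u_*$ solves $g(u^\flat)=g(u_b)$.

Admissible solutions and traces are defined in Section \ref{sec:sol}.

\begin{thm}[Vanishing viscosity limit]\label{thm:main}
Let $(\rho^\ve,u^\ve)$ be strong solutions of \eqref{eq:ns}--\eqref{eq:bc} with data as in Section \ref{subsec:data}.
Every sequence $\ve\to0$ has a subsequence along which $(\rho^\ve,\rho^\ve u^\ve)\to(\rho,\rho u)$ almost everywhere and in $L^1((0,T)\times(0,L))$ for all $L>0$.
The limit is an admissible solution of the Euler equations.
In particular, if it has a trace $(\rho^0,u^0)$ at $x=0$, then
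\begin{equation}\label{eq:trace}
  \rho^0(t)u^0(t)=j(t),\qquad u^0(t)\in\cA(t),\qquad\text{for a.e. }t.
\end{equation}
\end{thm}

\begin{cor}\label{cor:strong}
Suppose that the Euler equations have a Lipschitz solution $(\tilde\rho,\tilde u)$ on $[0,T]\times[0,\infty)$ with initial data $(\rho_0,u_0)$, with $\inf\tilde\rho>0$, equal to $(\rho_\infty,u_\infty)$ for large $x$, and such that $\tilde\rho\tilde u=j$ and $u_b\le\tilde u\le\hat u$ at $x=0$.
Then the whole family $(\rho^\ve,\rho^\ve u^\ve)$ converges to $(\tilde\rho,\tilde\rho\tilde u)$ in $L^1((0,T)\times(0,L))$ for all $L>0$.
\end{cor}

The corollary covers expansive layers of any amplitude, including sonic ones.

\subsection{Stationary layers}

For constant boundary data, the stationary solutions of \eqref{eq:ns}--\eqref{eq:bc} with limiting velocity $w$ are $u=U(x/\ve)$, $\rho=j/u$, where
\[
  U'=g(U)-g(w),\qquad U(0)=u_b,\qquad U(\infty)=w;
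\]
see \cite{MN}.
Since $g$ is strictly convex, this problem is solvable exactly when $w\in\cA$, except for the endpoint $w=u^\flat$, which corresponds to a standing shock.
These solutions satisfy the hypotheses of Theorem \ref{thm:main} and converge to the constant state $(j/w,w)$.
Hence \eqref{eq:trace} is false with any smaller closed set in place of $\cA$.
The set $\cA$ has the same form as for a scalar law with convex flux \cite{LeF}.

\section{Admissible solutions on the half-line}\label{sec:sol}

Let $\Sigma_T:=[0,T)\times[0,\infty)$.
A \emph{test function} is a Lipschitz function with compact support in $\Sigma_T$.
It need not vanish at $t=0$ or at $x=0$.
Let $\eta_0$ be the energy of $(\rho_0,u_0)$.

\begin{defn}
A pair $(\rho,u)$ with $\rho\ge0$ and $\rho(1+|u|+\rho^\theta)^3\in L^1_{\rm loc}(\Sigma_T)$ is an \emph{admissible solution} if there is a Radon measure $\Pi$ on $[0,T)$ with the following properties.
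\begin{itemize}
\item[(i)] For every test function $\vf$,
\begin{align}
  &\iint(\rho\vf_t+\rho u\vf_x)+\int\rho_0\vf(0,\cdot)\,dx+\int j\vf(\cdot,0)\,dt=0,\label{eq:mass}\\
  &\iint\big(\rho u\vf_t+(\rho u^2+p)\vf_x\big)+\int\rho_0u_0\vf(0,\cdot)\,dx+\int\vf(\cdot,0)\,d\Pi=0.\label{eq:mom}
\end{align}
\item[(ii)] $\Pi\ge g(\hat u)\,dt$.
\item[(iii)] For every test function $\vf\ge0$ and every Lipschitz function $\bar u(t)$ with $u_b\le\bar u\le\hat u$,
\begin{equation}\label{eq:ene}
  \begin{aligned}
  \iint(\eta\vf_t+q\vf_x)&+\int\eta_0\vf(0,\cdot)\,dx\\
  &+\int\vf(\cdot,0)\Big[\big(G(\bar u)-\bar ug(\bar u)\big)dt+\bar u\,d\Pi\Big]\ge0.
  \end{aligned}
\end{equation}
\end{itemize}
\end{defn}

In the interior, these are the Euler equations and the local energy inequality.
We say that $(\rho,u)$ has the \emph{trace} $(\rho^0,u^0)$ if the fluxes $\rho u$, $\rho u^2+p$ and $q$ at $(\cdot,x)$ converge in $L^1(0,T)$ to those of $(\rho^0,u^0)$, as $x\to0$ outside a null set.

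\begin{prop}\label{prop:trace}
Let $(\rho,u)$ have the integrability above and satisfy \eqref{eq:mass}--\eqref{eq:ene} for test functions that vanish at $x=0$.
If it has a trace, then it is admissible if and only if \eqref{eq:trace} holds.
\end{prop}

\begin{proof}
Write $\vf=\vf\min\{x/r,1\}+\vf\,(1-x/r)^+$ and let $r\to0$.
In each of \eqref{eq:mass}--\eqref{eq:ene}, the bulk and initial terms for the second piece tend to the integral of $-\vf(\cdot,0)$ against the trace of the flux.
So admissibility is equivalent to $\rho^0u^0=j$, $\Pi=g(u^0)\,dt$, $g(u^0)\ge g(\hat u)$ and $I(u^0,\bar u)\le0$ a.e.\ for each $\bar u$, where
\[
  \begin{aligned}
  I(w,\bar u)&:=G(w)-G(\bar u)-\bar u\big(g(w)-g(\bar u)\big)\\
  &=\int_{\bar u}^w(s-\bar u)g'(s)\,ds=\int_w^{\bar u}\big(g(s)-g(w)\big)ds.
  \end{aligned}
\]
The first integral shows that $I(w,\hat u)>0$ for $w>\hat u$, so admissibility implies \eqref{eq:trace}.
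Conversely, let $w\in\cA$.
If $u_b\le u_*$, then $g'\le0$ between $w$ and $\bar u$, and $I\le0$.
If $u_b>u_*$, then $\bar u=u_b$ and $g\le g(w)$ on $[w,u_b]$ by convexity, so again $I\le0$.
\end{proof}

\begin{rem}[Boundary entropy inequality]
The Dubois--LeFloch inequality for the energy is $I(u^0,u_b)\le0$.
It is strict at $u^0=u_*$ when $u_b<u_*$, and at $u^0=u^\flat$ when $u_b>u_*$.
In both cases it therefore admits velocities outside $\cA$.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Constants $c,C>0$ may depend on the data, on $T$ and on the test functions, but not on $\ve$.
Constants $c_0,C_0$ depend only on $\gamma$.
For a function $F$ we write $F(r|\bar r):=F(r)-F(\bar r)-F'(\bar r)(r-\bar r)$.
The energy relative to the far field is
\[
  \cE:=\frac12\rho(u-u_\infty)^2+\frac{p(\rho|\rho_\infty)}{\gamma-1}.
\]
The following bounds are proved in Section \ref{sec:est}.

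\begin{prop}\label{prop:bounds}
There is $a\in(0,1]$, depending only on $\gamma$, such that for all $L\ge1$,
\begin{gather}
  \sup_t\int\cE^\ve dx+\ve\iint(u^\ve_x)^2dx\,dt\le C,\label{eq:b1}\\
  \int_0^T\!\!\int_0^L\rho^\ve\big(|u^\ve|+(\rho^\ve)^\theta\big)^{3+a}\le CL,\qquad
  \int_0^T\!\!\int_0^L(\rho^\ve)^{\gamma+1}\le C(L),\label{eq:b2}\\
  \ve\int_0^T\|u^\ve\|_{L^\infty}^{2+a}\,dt\le C.\label{eq:b3}
\end{gather}
\end{prop}

The total momentum flux through the boundary is
\[
  \Pi^\ve(t):=g(u_b(t))-\ve\partial_xu^\ve(t,0).
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:cc} below, $(\rho^\ve,\rho^\ve u^\ve)$ converges a.e.\ along a subsequence.
Let $F$ be one of $\rho$, $\rho u$, $\rho u^2+p$, $\eta$, $q$.
Then $|F|\le C\rho(1+|u|+\rho^\theta)^3$, so H\"older's inequality and \eqref{eq:b2} give
\[
  \iint_B|F^\ve|\le C(L)\Big(\iint_B\rho^\ve\Big)^{\frac a{3+a}},\qquad B\subset(0,T)\times(0,L).
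\]
Since $\rho^\ve\to\rho$ in $L^1$ on this rectangle, $F^\ve$ is uniformly integrable and tends to $0$ in $L^1$ on $\{\rho=0\}$.
Setting $u=0$ there, we get $F^\ve\to F$ in $L^1((0,T)\times(0,L))$.
By \eqref{eq:b1} and \eqref{eq:b3}, $\ve u^\ve_x$ and $\ve u^\ve u^\ve_x$ tend to $0$ in the same space.
This proves \eqref{eq:mass}.
By Fatou's lemma the limit inherits \eqref{eq:b2} and the bound on $\int\cE\,dx$.

The viscous solution satisfies \eqref{eq:mom} with $p-\ve u_x$ in place of $p$ and $\Pi^\ve dt$ in place of $d\Pi$.
All the other terms converge.
Hence $\Pi(\phi):=\lim\int\phi\,\Pi^\ve dt$ exists for every Lipschitz $\phi$ with compact support in $[0,T)$, and \eqref{eq:mom} holds with $\Pi(\vf(\cdot,0))$ as its last term.
Proposition \ref{prop:mom} below gives
\begin{equation}\label{eq:pos}
  \Pi(\phi)\ge\int\phi\,g(\hat u)\,dt
\end{equation}
if $\phi\ge0$ vanishes near $t=0$.

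Let $\zeta_r(t):=\min\{(t/r^2-1)^+,1\}$ and test \eqref{eq:mom} with $\phi\,(1-\zeta_r)(1-x/r)^+$.
The energy bound gives $\int_0^r\rho|u|\,dx\le Cr^{\theta/\gamma}$, so
$|\Pi(\phi(1-\zeta_r))|\le C(r^{\theta/\gamma}+r)$.
Thus \eqref{eq:pos} holds for all $\phi\ge0$.
By the Riesz theorem $\Pi$ is a Radon measure.
It satisfies (ii) and has no atom at $0$.

Put $\Theta(w,\Pi):=G(w)+w(\Pi-g(w))$, so that $\partial_w\Theta=\Pi-g(w)$.
The viscous energy balance reads
\[
  \begin{aligned}
  \iint\big(\eta^\ve\vf_t+(q^\ve-\ve u^\ve u^\ve_x)\vf_x\big)&+\int\eta_0^\ve\vf(0,\cdot)\,dx\\
  &+\int\vf(\cdot,0)\,\Theta(u_b,\Pi^\ve)\,dt=\ve\iint\vf\,(u_x^\ve)^2.
  \end{aligned}
\]
Let $\vf$ and $\bar u$ be as in (iii), and let $\bar u_\delta:=\max\{u_b,\bar u-\delta\}$.
Apply Proposition \ref{prop:diss} below to $\zeta_r\vf\le\vf$ and $\bar u_\delta$.
It bounds the right-hand side from below by
\[
  \int\zeta_r\vf(\cdot,0)\big[\Theta(u_b,\Pi^\ve)-\Theta(\bar u_\delta,\Pi^\ve)\big]dt-o(1).
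\]
Letting $\ve\to0$, then $r\to0$ and then $\delta\to0$, we obtain \eqref{eq:ene}.
The last assertion follows from Proposition \ref{prop:trace}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
We use the relative energy method \cite{Daf}.
For a limit $(\rho,u)$ given by Theorem \ref{thm:main}, let
\[
  \mathcal H:=\frac12\rho(u-\tilde u)^2+\frac{p(\rho|\tilde\rho)}{\gamma-1},\qquad
  \mathcal Q:=u\mathcal H+(u-\tilde u)\big(p(\rho)-p(\tilde\rho)\big).
\]
Take \eqref{eq:ene} with $\bar u=\tilde u(\cdot,0)$.
Subtract \eqref{eq:mom} tested with $\vf\tilde u$ and \eqref{eq:mass} tested with $\vf\,[p'(\tilde\rho)/(\gamma-1)-\tilde u^2/2]$, and use the equations for $(\tilde\rho,\tilde u)$.
The terms containing $\Pi$ cancel, as do the other boundary and initial terms.
We get
\[
  \iint(\mathcal H\vf_t+\mathcal Q\vf_x)\ge\iint\vf\,\tilde u_x\big[\rho(u-\tilde u)^2+p(\rho|\tilde\rho)\big]\ge-C\iint\vf\mathcal H.
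\]
For $K\ge1$ we have $|\mathcal Q|\le C_K\mathcal H+CK^{-a}\rho(|u|+\rho^\theta)^{3+a}$, as one sees by treating the set $\{|u|+\rho^\theta\le K\}$ separately.
Since $\int\mathcal H\,dx$ is bounded, \eqref{eq:b2} gives $L^{-1}\int_0^T\!\int_0^L|\mathcal Q|\to0$ as $L\to\infty$.
Take $\vf=\phi(t)(1-x/L)^+$ and let $L\to\infty$.
Gronwall's lemma gives $\mathcal H=0$, so all subsequential limits coincide.
\end{proof}

\subsection{Mass coordinate}

From now on $(\rho,u)$ denotes the viscous solution.
Define
\[
  y:=\int_0^x\rho(t,x')\,dx',\qquad v:=\frac1\rho,\qquad \tau:=\ve u_x,\qquad \pi:=p-\tau.
\]
We call $\pi$ the effective pressure; it may be negative.
A dot denotes the time derivative at fixed $y$.
The material derivative is $DF=F_t+uF_x=\dot F+jF_y$, and \eqref{eq:ns} becomes
\begin{equation}\label{eq:lag}
  Dv=u_y,\qquad Du=-\pi_y,\qquad \ve u_y=v\tau,\qquad p=P(v).
\end{equation}
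At $y=0$ we have $jv-u=0$ and $ju+\pi=\Pi^\ve$.
To return to the variable $x$ we use
\begin{equation}\label{eq:back}
  \rho\,(DF+H_y)=\partial_t(\rho F)+\partial_x(\rho uF+H),\qquad u_y\tau\,dy=\ve u_x^2\,dx.
\end{equation}

\section{Viscous entropy production}

Let $\mu$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^{\frac{3-\gamma}{2(\gamma-1)}}$.
The exponent exceeds $-1/2$, so the density is square integrable.
The weak entropy pair generated by $\psi\in C^2(\bR)$ is \cite{LPT}
\[
  \eta^\psi:=\rho\int\psi(u+\rho^\theta s)\,d\mu,\qquad
  q^\psi:=\rho\int(u+\theta\rho^\theta s)\psi(u+\rho^\theta s)\,d\mu.
\]
We write it in terms of the pressure.
Let $\nu:=\theta/\gamma\in(0,1/2)$ and $h(r):=(r^+/\kappa)^\nu$ for $r\in\bR$.
Then $h(p)=\rho^\theta$ and $v=(p/\kappa)^{2\nu-1}$.
Define
\[
  S(r,u):=\int\psi\big(u+h(r)s\big)d\mu,\qquad R(r,u):=\int_0^rS_u(r',u)\,dr'.
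\]
The next lemma evaluates the entropy at the pressure $p$ and its flux at $\pi$.
As a result no derivative of $\rho$ appears.

\begin{lem}[Entropy balance]\label{lem:balance}
We have $\eta^\psi=\rho S(p,u)$, $q^\psi=u\eta^\psi+R(p,u)$ and
\begin{equation}\label{eq:balance}
  \begin{aligned}
  D\big[S(p,u)\big]+\partial_y\big[R(\pi,u)\big]
  =&-u_y\int_\pi^pS_{uu}(r,u)\,dr\\
  &-\big[S_u(p,u)-S_u(\pi,u)\big]\pi_y.
  \end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Integration by parts gives $(1+\theta)\int sF\,d\mu=\theta\int(1-s^2)F'\,d\mu$ for $F\in C^1$.
Hence
\[
  \partial_\rho\Big[\theta\rho^{1+\theta}\!\int s\,\psi(u+\rho^\theta s)\,d\mu\Big]=\theta^2\rho^{2\theta}S_u(p,u)=p'(\rho)S_u(p,u).
\]
So the bracket equals $R(p,u)$, which gives the formula for $q^\psi$.
Differentiating the bracket in $u$ gives $\partial_v[S(P(v),u)]=-R_u(p,u)$.
By \eqref{eq:lag},
\[
  \begin{aligned}
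  D[S(p,u)]&=-R_u(p,u)u_y-S_u(p,u)\pi_y,\\
  \partial_y[R(\pi,u)]&=R_u(\pi,u)u_y+S_u(\pi,u)\pi_y.
  \end{aligned}
\]
The sum is \eqref{eq:balance}.
\end{proof}

For $a\in(0,1]$ and $b:=a\nu$, define
\[
  \fd:=u_y\int_\pi^p\big(1+|u|+h(r)\big)^adr,\qquad \ff:=\ve|\pi|^{b-1}\pi_y^2.
\]
Since $u_y$ has the sign of $p-\pi$, we have $\fd\ge0$.
On $\{\pi=0\}$, where $\pi_y=0$ a.e., we set $\ff=0$.

\begin{lem}\label{lem:cross}
Suppose that $|\int s\,\psi''(w+\sigma s)\,d\mu|\le N\sigma^a$ for all $w\in\bR$ and $\sigma>0$.
Then for all $w$,
\[
  \big|S_u(p,w)-S_u(\pi,w)\big|\,|\pi_y|\le C_0N\sqrt{\fd\,\ff}.
\]
\end{lem}

\begin{proof}
Let $M:=\max\{p,\pi\}$ and $\Delta:=|p-\pi^+|$.
Integrating the hypothesis in $\sigma$ and using $\nu+b<1$,
\[
  |S_u(p,w)-S_u(\pi,w)|\le N\big|h(p)^{1+a}-h(\pi)^{1+a}\big|\le C_0NM^{\nu+b-1}\Delta.
\]
On the other hand, $|\int_\pi^ph(r)^adr|\ge c_0M^b\Delta$ and $v\ge c_0M^{2\nu-1}$.
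We also have $|\tau||\pi|^{b-1}\ge\Delta M^{b-1}$.
This is clear if $|\pi|\le M$.
Otherwise $\pi<-p$, so $\Delta=M=p$ and $|\tau||\pi|^{b-1}\ge|\pi|^b\ge p^b$.
As $\ve u_y=v\tau$, we conclude that $\fd\,\ff\ge c_0M^{2\nu+2b-2}\Delta^2\pi_y^2$.
\end{proof}

The next estimate takes the place of the bound on $\partial_x\rho$ in \cite{CP}.
It is proved in Section \ref{subsec:weighted}, and it fixes the exponent $a$.

\begin{prop}\label{prop:weighted}
There is $a\in(0,1]$, depending only on $\gamma$, such that $\iint(\fd+\ff)\,dy\,dt\le C$.
\end{prop}

If $\psi''$ is globally $a$-H\"older continuous, then $|S_{uu}|\le C(1+|u|+h)^a$.
Moreover Lemma \ref{lem:cross} applies, because $\int s\,d\mu=0$.
By \eqref{eq:back} and \eqref{eq:balance}, for such $\psi$,
\begin{equation}\label{eq:L1}
  \iint\Big|\partial_t\eta^\psi+\partial_x\big[u\eta^\psi+R(\pi,u)\big]\Big|\,dx\,dt\le C.
\end{equation}

\section{Compensated compactness}

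Let $O:=(0,T)\times(0,\infty)$.
We use the following local compactness theorem of Chen and Perepelitsa \cite{CP}; the case $\gamma\le5/3$ is due to LeFloch and Westdickenberg \cite{LW}.

\begin{thm}\label{thm:CP}
Let $(\rho_n,u_n)$ be measurable on $O$, with $\rho_n\ge0$ and with $\rho_n^{\gamma+1}+\rho_n^{\gamma+\theta}+\rho_n|u_n|^3$ bounded in $L^1_{\rm loc}(O)$.
Suppose that for every $\psi\in C_c^2(\bR)$ the sequence $\partial_t\eta^\psi(\rho_n,u_n)+\partial_xq^\psi(\rho_n,u_n)$ is precompact in $H^{-1}_{\rm loc}(O)$.
Then a subsequence of $(\rho_n,\rho_nu_n)$ converges a.e.
\end{thm}

We also use Murat's lemma \cite{Mur}.
It states that a sequence is precompact in $H^{-1}_{\rm loc}$ if it is bounded in $W^{-1,r}_{\rm loc}$ for some $r>2$ and is the sum of a sequence bounded in $L^1_{\rm loc}$ and one precompact in $H^{-1}_{\rm loc}$.

\begin{prop}\label{prop:cc}
Every sequence $\ve\to0$ has a subsequence along which $(\rho^\ve,\rho^\ve u^\ve)$ converges a.e.
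\end{prop}

\begin{proof}
The integrability required by Theorem \ref{thm:CP} follows from \eqref{eq:b2}.
If $\psi$ is supported in $[-K,K]$, then
\[
  |\eta^\psi|+|q^\psi|\le C_K\|\psi\|_\infty\,\rho\,(1+\rho^\theta)\,\mu\big\{s:|u+\rho^\theta s|\le K\big\}.
\]
For $\gamma\le3$ the density of $\mu$ is bounded, so this is at most $C_K\|\psi\|_\infty\rho$.
For $\gamma>3$ we have $2(1+\theta)<\gamma+\theta$.
In both cases \eqref{eq:b2} bounds $\eta^\psi$ and $q^\psi$ in $L^r_{\rm loc}$, for some $r>2$, by $C_K\|\psi\|_\infty$.
By uniform approximation it therefore suffices to treat $\psi\in C_c^\infty$.

For such $\psi$, \eqref{eq:L1} shows that $\partial_t\eta^\psi+\partial_xq^\psi$ is the sum of a term bounded in $L^1$ and of $\partial_x[R(p,u)-R(\pi,u)]$.
The bracket is at most $\|\psi'\|_\infty|\tau|$ in absolute value, and $\iint\tau^2dx\,dt\le C\ve$ by \eqref{eq:b1}.
Murat's lemma and Theorem \ref{thm:CP} complete the proof.
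\end{proof}

\section{Boundary fluxes}

The viscous stress at $x=0$ is of order one, and the energy dissipated in the layer does not vanish.
To control both, we test the equations against weights that decay on the scale $y\sim\ve$.
By \eqref{eq:lag}, $\ell:=\log v$ satisfies $\ve D\ell=\tau$, an identity that is classical in the one-dimensional theory \cite{AKM}.
Let $\ell_b:=-\log\rho_b$.
If $A$ and $A_y$ decay exponentially in $y$, integration by parts over $y>0$ gives
\begin{align}
  \int A\dot u\,dy&=A|_{y=0}\,\Pi^\ve+\int A_y\,(ju+\pi)\,dy,\label{eq:w1}\\
  \int A\dot v\,dy&=\int A_y\,(jv-u)\,dy,\label{eq:w2}\\
  \int A\dot\ell\,dy&=j\int A_y\,(\ell-\ell_b)\,dy+\frac1\ve\int A\tau\,dy.\label{eq:w3}
\end{align}
The left-hand sides are negligible after averaging in time.

\begin{lem}\label{lem:thin}
Let $J\subset(0,T)$ be compact.
For $t\in J$ and $r\in(0,1]$,
\begin{equation}\label{eq:thin}
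  \int e^{-y/r}\big(|u|+v+|\ell|\big)dy\le C\sqrt r.
\end{equation}
In particular $y\le r$ implies $x\le C\sqrt r$.
If $A(t,y)$ is Lipschitz in $t$, vanishes for $t\notin J$ and satisfies $|A|+|\dot A|\le Ce^{-cy/\ve}$, then $\iint A\dot F\,dy\,dt\to0$ for $F=u,v,\ell$.
\end{lem}

\begin{proof}
By \eqref{eq:b1}, $|u|$ and $\rho^\theta$ are each bounded by a constant plus a function bounded in $L^2(dy)$.
Hence $\int e^{-y/r}(|u|+\rho^\theta)\,dy\le C\sqrt r$ for all $t$.
Let $V_r(t):=\int e^{-y/r}v\,dy=\int e^{-y/r}dx$.
By \eqref{eq:massint} below, $V_r\le C$.
By \eqref{eq:w2},
\[
  rV_r'=-jV_r+\int e^{-y/r}u\,dy.
\]
Since $j\ge c$, we get $V_r(t)\le Ce^{-ct/r}+C\sqrt r$.
This proves \eqref{eq:thin}, because $|\ell|\le v+\rho^\theta/\theta$.
For $y\le r$ we have $x=\int_0^yv\le eV_r$.
The last claim follows by integrating by parts in $t$.
\end{proof}

\begin{prop}\label{prop:mom}
For every Lipschitz $\phi\ge0$ with compact support in $(0,T)$,
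\[
  \liminf_{\ve\to0}\int\phi\,\Pi^\ve dt\ge\int\phi\,g(\hat u)\,dt.
\]
\end{prop}

\begin{proof}
Fix $\delta>0$ and define
\[
  w:=\hat u+\delta,\qquad \lambda:=\frac{wg'(w)}j,\qquad \alpha(t,y):=e^{-\lambda(t)y/\ve}.
\]
The rate $\lambda$ is Lipschitz and bounded below by a positive constant.
The function $\omega:=-\alpha_y=\lambda\alpha/\ve$ is a probability density in $y$.
Take $A=\alpha$ and add \eqref{eq:w1}, $j$ times \eqref{eq:w2} and $-\lambda$ times \eqref{eq:w3}.
The terms in $u$ cancel, and $\pi+\tau+j^2v=g(jv)$.
Thus
\begin{equation}\label{eq:grade}
  \Pi^\ve=\int\omega\,\big[g(jv)-\lambda j(\ell-\ell_b)\big]dy+\int\alpha\,\big(\dot u+j\dot v-\lambda\dot\ell\big)dy.
\end{equation}
Now $g(jv)=j^2e^\ell+\kappa e^{-\gamma\ell}$ is convex in $\ell$, with slope $\lambda j$ at $jv=w$.
So $g(jv)\ge g(w)+\lambda j\log(jv/w)$.
When we insert this in \eqref{eq:grade} the unknown $\ell$ cancels, and the first integral is at least
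\[
  g(w)-wg'(w)\log(w/u_b).
\]
The second integral tends to $0$ after integration against $\phi$, by Lemma \ref{lem:thin}.
At each time either $\hat u=u_b$ or $g'(\hat u)=0$.
Hence the last display converges uniformly to $g(\hat u)$ as $\delta\to0$.
\end{proof}

The next proposition is a lower bound on the energy dissipated in the layer.
Its proof uses the quadratic form by which Matsumura and Nishihara \cite{MN} proved the stability of expansive layers under small perturbations.
We need this form to be nonnegative for perturbations of any size.

\begin{prop}\label{prop:diss}
Let $\delta>0$ and let $\bar u(t)$ be Lipschitz.
Suppose that at each time either $\bar u=u_b$ or $u_b<\bar u\le u_*-\delta$.
For every test function $\vf\ge0$ that vanishes near $t=0$, as $\ve\to0$,
\[
  \ve\iint\vf\,u_x^2\,dx\,dt\ge\int\vf(t,0)\int_{u_b}^{\bar u}\big(g(w)-\Pi^\ve\big)dw\,dt-o(1).
\]
\end{prop}

\begin{proof}
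For each $t$ let $U(t,\cdot)$ be the stationary layer from $u_b$ to $\bar u$, written in the mass coordinate:
\[
  \ve U_y=V\bar\tau,\qquad U(t,0)=u_b,\qquad V:=U/j,\qquad \bar\tau:=g(U)-g(\bar u).
\]
It is constant when $\bar u=u_b$, and otherwise it increases to $\bar u$.
Define the weights
\[
  A_1:=\bar u-U,\qquad A_2:=P(V)-P(\bar u/j).
\]
Since $\bar\tau=A_2-jA_1$, we have $0\le\bar\tau\le P(V)$.
When $\bar u>u_b$, the equation reads $\ve\partial_yA_1=-KA_1$.
Here $K$ is a smooth function of $(A_1,j,\bar u)$, bounded below by a positive constant because $\bar u\le u_*-\delta$.
This equation and its derivative in the parameters give
\begin{equation}\label{eq:decay}
  |A_i|+|\dot A_i|+\ve|\partial_yA_i|\le Ce^{-cy/\ve},\qquad i=1,2.
\end{equation}
The weights are continuous in $t$ and vanish at the remaining times.
So they are Lipschitz in $t$, and \eqref{eq:decay} holds for a.e.\ $t$.

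Let $r:=v/V$.
Minimizing over $\tau$, and using Bernoulli's inequality $r^{-\gamma}\ge1+\gamma(r^{-1}-1)$, we find
\[
  (r\tau-\bar\tau)(\tau-\bar\tau)\ge-\bar\tau^2\frac{(r-1)^2}{4r},\qquad
  P(v|V)\ge\gamma P(V)\frac{(r-1)^2}r.
\]
As $0\le\bar\tau\le P(V)$, it follows that
\[
  (u_y-U_y)(\tau-\bar\tau)+U_yP(v|V)
  =\frac V\ve\Big[(r\tau-\bar\tau)(\tau-\bar\tau)+\bar\tau P(v|V)\Big]\ge0.
\]
Since $\tau=P(v)-\pi$, this can be written as
\begin{equation}\label{eq:calib}
  u_y\tau\ge\cL:=(u-U)_y\,\bar\tau+U_y\big[P(V)+P'(V)(v-V)-\pi\big].
\end{equation}
Integrate the first term by parts, using $u=U$ at $y=0$ and $\bar\tau_y=(j+P'(V)/j)U_y$.
What remains depends on the solution only through the two conserved fluxes.
By \eqref{eq:w1} and \eqref{eq:w2},
\begin{equation}\label{eq:Lint}
  \begin{aligned}
  \int_0^\infty\cL\,dy&=\int U_y\Big[g(U)-(ju+\pi)+\frac{P'(V)}j(jv-u)\Big]dy\\
  &=\int_{u_b}^{\bar u}\big(g(w)-\Pi^\ve\big)dw+\int\big(A_1\dot u+A_2\dot v\big)dy.
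  \end{aligned}
\end{equation}

It remains to localize.
If $\pi<0$, then $p\le\tau$ and $|\pi|\le\tau$, so $\rho\,\pi^-\le C(1+\tau^2)$.
Since $P'(V)v\le0$, \eqref{eq:decay} gives
\[
  \cL\le C\ve^{-1}e^{-cy/\ve}\big(1+v+v\tau^2\big).
\]
We have $\int e^{-y}v\,dy\le C$ and $\iint v\tau^2dy\,dt\le C\ve$.
So the integral of $\cL^+$ over $\{y>\sqrt\ve\}$ tends to $0$.
For the times under consideration, $y\le\sqrt\ve$ implies $x\le C\ve^{1/4}$ by Lemma \ref{lem:thin}.
With \eqref{eq:b1} and \eqref{eq:calib} we obtain
\[
  \begin{aligned}
  \ve\iint\vf\,u_x^2\,dx\,dt&\ge\int\vf(t,0)\int_0^{\sqrt\ve}u_y\tau\,dy\,dt-C\ve^{1/4}\\
  &\ge\int\vf(t,0)\int_0^\infty\cL\,dy\,dt-o(1).
  \end{aligned}
\]
Now insert \eqref{eq:Lint}.
Its last term is negligible by Lemma \ref{lem:thin} and \eqref{eq:decay}.
\end{proof}

\section{Estimates}\label{sec:est}

This section proves Propositions \ref{prop:bounds} and \ref{prop:weighted}.

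\subsection{Energy}

Let $(\check\rho,\check u)(t,x)$ interpolate linearly between $(\rho_b,u_b)$ at $x=0$ and $(\rho_\infty,u_\infty)$ at $x=1$, and be constant for $x\ge1$.
Let $w:=u-\check u$, $\check p:=p(\check\rho)$ and $\mathcal H:=\frac12\rho w^2+p(\rho|\check\rho)/(\gamma-1)$.
Then
\[
  \begin{aligned}
  &\partial_t\mathcal H+\partial_x\big[u\mathcal H+w(\pi-\check p)\big]+\ve u_xw_x\\
  &\qquad=-\rho w\,D\check u-w\check p_x-(p-\check p)\check u_x-\frac{\rho-\check\rho}{\check\rho}\,D\check p.
  \end{aligned}
\]
On the right, the two terms containing $u$ without a factor $\rho$ cancel.
So the right-hand side is at most $C(1+\mathcal H)\mathbf1_{x\le1}$.
The flux vanishes at $x=0$, and Gronwall's lemma gives \eqref{eq:b1}.

Since $|\rho-\rho_\infty|\le\rho_\infty/2+C\cE$, every interval $I$ satisfies
\begin{equation}\label{eq:massint}
  \tfrac12\rho_\infty|I|-C\le\int_I\rho\,dx\le2\rho_\infty|I|+C.
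\end{equation}
Each interval of a fixed large length thus has mass at least $1$, and by \eqref{eq:b1} it contains a point where $|u|\le C$.
Hence, for $a\in[0,1]$,
\begin{equation}\label{eq:sup}
  \|u\|_{L^\infty}^{2+a}\le C+C\int(1+|u|)^au_x^2\,dx.
\end{equation}

\subsection{Effective pressure}

Let $p_\infty:=p(\rho_\infty)$ and $p_b:=p(\rho_b)$.

\begin{lem}\label{lem:fisher}
Let $\beta\in C^2(\bR)$ be convex, with $\beta''$ bounded and $\beta(p_\infty)=\beta'(p_\infty)=0$.
Then
\[
  \begin{aligned}
  &\frac d{dt}\int\big[\beta(\pi)-\beta(p)\big]dx+\ve\int\beta''(\pi)\pi_y^2\,dy\\
  &\qquad\le\int u_y\int_\pi^p\big(r+(\gamma-1)p\big)\beta''(r)\,dr\,dy+u_b\,\beta\Big(p_b+\frac{\ve u_b'}{u_b}\Big).
  \end{aligned}
\]
\end{lem}

\begin{proof}
The first integral is $\int B(v,u_y)\,dy$, where
$B(v,z):=v[\beta(P(v)-\ve z/v)-\beta(P(v))]$.
At $z=u_y$,
\[
  B_z=-\ve\beta'(\pi),\qquad B_v=\int_\pi^p\big(r+(\gamma-1)p\big)\beta''(r)\,dr.
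\]
The chain rule and an integration by parts give
\[
  \frac d{dt}\int B\,dy=\int B_v\dot v\,dy-\int(B_z)_y\,\dot u\,dy-u_b'B_z\big|_{y=0}.
\]
For a strong solution this follows by mollifying $(v,u)$ in time, since $B_z\in L^2(0,T;H^1)$.
Substitute $\dot v=u_y-jv_y$ and $\dot u=-\pi_y-ju_y$.
The terms containing $j$ add up to $j\int\partial_y(u_yB_z-B)\,dy$.
With $\pi_0:=\pi(t,0)$ we get
\[
  \begin{aligned}
  \frac d{dt}\int B\,dy=&\int B_vu_y\,dy-\ve\int\beta''(\pi)\pi_y^2\,dy\\
  &+u_b\Big[\beta(\pi_0)+\beta'(\pi_0)\Big(p_b+\frac{\ve u_b'}{u_b}-\pi_0\Big)-\beta(p_b)\Big].
  \end{aligned}
\]
By convexity, and since $\beta\ge0$, the bracket is at most $\beta(p_b+\ve u_b'/u_b)$.
\end{proof}

\subsection{Weighted dissipation}\label{subsec:weighted}

We combine Lemma \ref{lem:fisher} with an entropy of slightly more than quadratic growth.
Moments of this kind were used for a different purpose in \cite{MelV}.
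Let
\[
  k:=2+2\sup_\ve\Big(\|u_0^\ve\|_\infty+\|\rho_0^\ve\|_\infty^\theta+\|u_b\|_\infty+\|\rho_b\|_\infty^\theta\Big).
\]
Where $|u|+u_b+\rho^\theta\ge k$, either $|u-u_\infty|\ge1$ or $\rho^\theta\ge\rho_\infty^\theta+1$.
In both cases $\rho\le C\cE$.
Therefore
\begin{equation}\label{eq:level}
  \int\mathbf1_{\{|u|+u_b+\rho^\theta\ge k\}}\,dy\le C.
\end{equation}
For $a\in(0,1]$ let $\Psi$ be the even function with $\Psi(0)=0$ and
\[
  \Psi''(\xi)=\big(|\xi|^a-k^a\big)^+.
\]

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
Here $S$ and $R$ are generated by $\Psi$.
The constants $C$ may depend on $a$, while $c_0$ and $C_0$ do not.

For $\sigma\ge0$ we have $|w+\sigma s|\ge(|w|+\sigma)/2$ on a set of $\mu$-measure at least $c_0$.
Hence, for some large $k_a$,
\begin{align}
  S_{uu}(r,w)&\ge c_0\big(|w|+h(r)\big)^a-k^a,\label{eq:S1}\\
  S(r,w)&\ge c_0\big(|w|+h(r)\big)^{2+a}\qquad\text{if }|w|+h(r)\ge k_a.\label{eq:S2}
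\end{align}

Next, $\Psi$ satisfies the hypothesis of Lemma \ref{lem:cross} with $N=C_0a$.
Indeed, let $z:=w/\sigma$.
Since $\int s\,d\mu=0$, for any constant $m$,
\[
  \Big|\int s\,\Psi''(w+\sigma s)\,d\mu\Big|\le\sigma^a\int\big||z+s|^a-m\big|\,d\mu.
\]
If $|z|\ge2$, take $m=|z|^a$; the integrand is at most $a$.
If $|z|<2$, take $m=1$; the integrand is at most $3a\,\big|\log|z+s|\big|$.
The logarithm has bounded integral because the density of $\mu$ is square integrable.

Let $X(t):=\int S(p,u-u_b)\,dy$.
Let $\mathcal D(t)$ and $\mathcal F(t)$ be the integrals of $\fd$ and $\ff$ over $(0,t)\times(0,\infty)$.
For a strong solution, $X$ and $\mathcal D$ are finite.
Identity \eqref{eq:balance} holds with $u-u_b$ in place of $u$, with the additional term $-u_b'S_u(p,u-u_b)$ on the right.
Its integral in $y$ is at most $C(1+X)$, by \eqref{eq:level} and $|\Psi'|\le C(\Psi+\mathbf1_{|\xi|\ge k})$.

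There are no initial or boundary contributions.
Indeed $X(0)=0$ and $S(p_b,0)=0$ by the choice of $k$, and $R(\cdot,0)=0$ because $\Psi$ is even.
Using \eqref{eq:b1}, \eqref{eq:S1} and Lemma \ref{lem:cross}, we obtain
\begin{equation}\label{eq:XD}
  X(t)+c_0\mathcal D(t)\le C+C\int_0^tX\,ds+C_0a\sqrt{\mathcal D(t)\mathcal F(t)}.
\end{equation}

To bound $\mathcal F$, apply Lemma \ref{lem:fisher} with $\beta''(r)=(\delta+|r|)^{b-1}$, $\delta>0$.
Uniformly in $\delta$, we have $\beta(r)\le C(r-p_\infty)^2$ for all $r$, and $\beta(r)\le r^{1+b}/b$ for $r\ge p_\infty$.
The first bound and \eqref{eq:data} control the initial and boundary terms.
It also gives $\beta(p)\le C\cE$ where $\rho^\theta\le k_a$.
Elsewhere we use $p^{1+b}\le C_0\rho\,h(p)^{2+a}$ and \eqref{eq:S2}.
Thus
\[
  \int\beta(p)\,dx\le C+\frac{C_0}aX.
\]
We also claim that
\[
  u_y\int_\pi^p\big(r+(\gamma-1)p\big)\beta''(r)\,dr\le\frac{C_0}a\,\fd.
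\]
If $\pi\ge p/2$, then $p\le2r$ on the range of integration, and the integrand lies between $0$ and $2\gamma r^b$.
If $\pi<p/2$, then $u_y>0$, and the integrand is negative for $r<-\gamma p$.
The integral is then at most
\[
  \gamma p\int_{-\gamma p}^p|r|^{b-1}dr\le\frac{C_0}a\int_{p/2}^ph(r)^adr,
\]
which proves the claim.
Integrating Lemma \ref{lem:fisher} in time and letting $\delta\to0$, we get
\begin{equation}\label{eq:F}
  \mathcal F(t)\le C+\frac{C_0}a\big(X(t)+\mathcal D(t)\big).
\end{equation}

By \eqref{eq:F},
\[
  a\sqrt{\mathcal D\mathcal F}\le a^{1/2}\mathcal D+a^{3/2}\mathcal F\le C+C_0\sqrt a\,(X+\mathcal D).
\]
For $a$ small enough, depending only on $\gamma$, the last term of \eqref{eq:XD} is therefore absorbed by the left-hand side.
Gronwall's lemma and \eqref{eq:F} give
\begin{equation}\label{eq:closed}
  \sup_tX(t)+\mathcal D(T)+\mathcal F(T)\le C.\qedhere
\end{equation}
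\end{proof}

\subsection{Higher integrability}

\begin{proof}[Proof of Proposition \ref{prop:bounds}]
We have already proved \eqref{eq:b1}.
Since $\fd\,dy\ge\ve(1+|u|)^au_x^2\,dx$, \eqref{eq:b3} follows from \eqref{eq:sup} and \eqref{eq:closed}.

For the first bound in \eqref{eq:b2} we use an odd generator, as in \cite{LPT}.
Let $S$ and $R$ now be generated by $\psi(\xi):=\sgn(\xi)\Psi(\xi)$.
Then $\psi''$ is $a$-H\"older continuous, so \eqref{eq:L1} holds.
By \eqref{eq:level}, \eqref{eq:S2} and \eqref{eq:closed}, $\int|\eta^\psi|\,dx\le C$ at all times.
Integrating the expression in \eqref{eq:L1} against $\min\{x,L\}$ gives
\begin{equation}\label{eq:flux}
  \int_0^T\!\!\int_0^L\big[\rho uS(p,u)+R(\pi,u)\big]dx\,dt\le CL.
\end{equation}
We have $S(r,0)=0$ and $S_u(r,u)\ge c(|u|+h(r))^{1+a}-C$.
If $\pi<0$, then $R(\pi,u)=\pi\psi'(u)$ and $|\pi|\le|\tau|$.
With $n:=1+\nu(1+a)<2$, it follows that
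\[
  uS(p,u)\ge c|u|^{3+a}-C,\qquad R(\pi,u)\ge c(\pi^+)^n-C-C|\tau||u|^{1+a}.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:b3} and \eqref{eq:closed},
\[
  \int_0^T\!\!\int_0^L|\tau||u|^{1+a}\le\mathcal D(T)^{1/2}\Big(\ve L\int_0^T\|u\|_{L^\infty}^{2+a}dt\Big)^{1/2}\le C\sqrt L.
\]
So \eqref{eq:flux} and \eqref{eq:massint} bound the integrals of $\rho|u|^{3+a}$ and $(\pi^+)^n$ by $CL$.
The same bound holds for $\rho^{1+\theta(3+a)}=Cp^n$, because $p^n\le C((\pi^+)^n+1+\tau^2)$.

The second bound in \eqref{eq:b2} is obtained as in \cite{CP,LW}.
Let $\chi\ge0$ be smooth, compactly supported in $[0,\infty)$ and equal to $1$ on $[0,L]$.
Test the momentum equation with $\chi(x)y$, which vanishes at $x=0$.
As $Dy=j$,
\[
  \frac d{dt}\int\rho u\chi y\,dx=\int\Big[j\chi\rho u+\chi'y(\rho u^2+\pi)+\chi\rho\pi\Big]dx.
\]
By \eqref{eq:b1} and \eqref{eq:massint}, $\iint\chi\rho\pi\le C(L)$.
It remains to note that $\rho\pi\ge\frac12\rho p-C(1+\tau^2)$.
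\end{proof}

\subsection{Existence for fixed viscosity}\label{subsec:exist}

This subsection is not used in the proof of Theorem \ref{thm:main}, and here constants may depend on $\ve$.
Local strong solutions are obtained by the standard iteration between the transport equation and the linear parabolic equation in \eqref{eq:lag}; see \cite{AKM}, and \cite{MN} for constant inflow data.
They continue as long as $v$, $1/v$ and the $H^1$ norms stay bounded.
We check these bounds on $[0,T]$, following Kazhikhov's argument \cite{AKM}.

Define $\Phi$ by $\Phi_x=\rho u$ and $\Phi_t=-\rho u^2-\pi$, so that $D(\ve\ell-\Phi)=p\ge0$.
By \eqref{eq:b1}, the oscillation of $\Phi$ on $[0,T]\times I$ is bounded uniformly over unit intervals $I$.
By \eqref{eq:sup} with $a=0$, particle paths have bounded length, and each starts at $t=0$ or at $x=0$.
So $\ell$ is bounded below.
Then $p$ is bounded, and $\ell$ is bounded above as well.

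Next apply Lemma \ref{lem:fisher} with $\beta(r)=(r-p_\infty)^2$, and put $Y:=\|\pi-p_\infty\|_{L^2}^2$.
The right-hand side is at most
\[
  C+C\|\tau\|_{L^2}^2\big(1+\|\pi-p_\infty\|_{L^\infty}\big)\le\ve\|\pi_y\|_{L^2}^2+C\big(1+\|\tau\|_{L^2}^2\big)(1+Y).
\]
By \eqref{eq:b1} and Gronwall's lemma, $\sup_tY$ and $\iint\pi_y^2$ are bounded.
This bounds $u_y$ in $L^\infty(0,T;L^2)$ and $\pi(\cdot,0)$ in $L^2(0,T)$.
Finally $\ve D\ell_y+\gamma p\,\ell_y=-\pi_y$, with $j\ell_y=\tau/\ve-\ell_b'$ at $y=0$.
Hence $\ell_y$ is bounded in $L^\infty(0,T;L^2)$.

\end{document}
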